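\documentclass[a4paper,11pt]{amsart}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Bord}[1]{\mathbf{Bord}_{1,2,3}^{#1}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\boxtimes}
\newcommand{\To}{\Rightarrow}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\proj}{proj}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
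\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}

\title[Once-extended 3D TQFTs with arbitrary target]{Once-extended 3D TQFTs with arbitrary target are Reshetikhin--Turaev theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify once-extended 3-dimensional TQFTs with values in an arbitrary symmetric monoidal bicategory. Evaluation on the circle identifies the bicategory of such theories with the 2-groupoid of non-degenerate ribbon objects, and every theory is computed by the Reshetikhin--Turaev surgery formula. This extends a theorem of Lim on equivalence classes of linear theories over an algebraically closed field. We deduce the linear classification over every commutative ring, and prove by Kirby calculus the presentation of the bordism bicategory announced by Bartlett--Douglas--Schommer-Pries--Vicary.
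\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The construction of Reshetikhin and Turaev \cite{RT} turns a modular tensor category into a 3-dimensional topological quantum field theory (TQFT). Lim \cite{Lim} recently extended this construction to circles, and showed that it accounts for every symmetric monoidal functor
\[ \Bord{}\longrightarrow 2\mathbf{Vect}_k . \]
Here $k$ is an algebraically closed field, and the source is the oriented bordism bicategory or one of five central extensions of it. The resulting classification is a bijection between sets of equivalence classes. A remark in \cite[\S5.3]{Lim} leaves open whether it comes from an equivalence of bicategories.

In this paper we prove that it does, and we remove every assumption on the target. A \emph{ribbon object} in a symmetric monoidal bicategory $\B$ is an object $C$ with a multiplication $m$, a unit $i$, a braiding and a twist, subject to internal versions of the axioms of a ribbon category. We call it \emph{non-degenerate} if the right adjoints of $m$ and $i$ are also left adjoints and the Hopf pairing is perfect (Definitions \ref{defn:ribbon} and \ref{defn:nondeg}). Non-degeneracy is a property, with no further data to choose.

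\begin{thmA}[\S\ref{subsection:classify}]\label{thmA:main}
Let $\B$ be any symmetric monoidal bicategory. Evaluation on the circle is an equivalence from the bicategory of symmetric monoidal functors $\Bord{\mathrm{csig}/2}\to\B$ to the 2-groupoid of non-degenerate ribbon objects in $\B$, balanced braided monoidal equivalences, and monoidal 2-isomorphisms.

Each non-degenerate ribbon object has a canonical \emph{anomaly} $z\in\Aut(i)$, and the same statement holds for
\begin{enumerate}
\item $\Bord{\mathrm{or}}$, if one requires $z=\id$;
\item $\Bord{\mathrm{csig}}$, if one adds a square root $r\in\Aut(i)$ of $z$;
\item $\Bord{\mathrm{sig}/2}$, $\Bord{\mathrm{sig}}$ and $\Bord{p_1}$, if one adds an element $r\in\Aut(\id_\one)$ such that $r^t$ acts on $i$ as $z$, where $t=1,2,6$ respectively.
\end{enumerate}
In \textup{(2)} and \textup{(3)}, equivalences are required to preserve $r$.
\end{thmA}

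The inverse equivalence is a Reshetikhin--Turaev construction. A non-degenerate ribbon object has a canonical Kirby colour and a canonical trace $\nu^\dag$ on the sphere. We define an evaluation $\br{j,L}$ for a handlebody $j$ embedded in a ball, together with a framed link $L$ carrying the Kirby colour.

\begin{thmA}[\S\ref{subsection:classify}]\label{thmA:rt}
Let $Z$ be a theory as in Theorem \ref{thmA:main}. Let $M$ be a connected bordism of weight $n$ from a closed surface to the empty surface, presented as the complement of an embedded handlebody $j$ after surgery on $L\subset S^3$. Then
\[ Z(M,n)=\nu^\dag\circ z^{(n-\sigma(L)+\#L+1)/2}\,\br{j,L}, \]
where $\sigma(L)$ is the signature of the linking matrix and fractional powers of $z$ are taken using $r$. These values determine $Z$ on all 2-morphisms.
\end{thmA}

For linear targets we make the answer explicit. Given a commutative ring $R$, let $2\mathbf{Vect}_R$ be the bicategory of small Cauchy-complete $R$-linear categories. Call an $R$-linear ribbon category \emph{modular over $R$} if it satisfies two conditions:
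\begin{itemize}
\item it is equivalent to the category $\proj A$ of finitely generated projective modules over a separable $R$-algebra $A$ which is finitely generated and projective over $R$;
\item its base change to each algebraically closed field is a finite direct sum of modular tensor categories.
\end{itemize}

\begin{thmA}[\S\ref{subsection:linear}]\label{thmA:rings}
For every commutative ring $R$, the non-degenerate ribbon objects of $2\mathbf{Vect}_R$ are exactly the modular categories over $R$.
\end{thmA}

Taking $R=k$ and passing to equivalence classes recovers \cite[Theorems C and D]{Lim}.

\subsection{Presentations of the bordism bicategory}

The linear classification over $k$ was first formulated by Bartlett, Douglas, Schommer-Pries and Vicary \cite{BDSV4}, who derived it from a finite presentation $\mathcal O$ of $\Bord{\mathrm{or}}$. They stated this presentation in \cite[Corollary 2]{BDSV2}, conditionally on a Cerf-theoretic result that was left unpublished. Large parts of the required Cerf theory are now due to Ha\"ioun \cite{Haioun} and Sytilidis \cite{Sytilidis}. According to \cite{Lim}, the argument is to be completed by Bartlett, Douglas and Sytilidis, in work which to our knowledge has not yet appeared. The linear theories themselves can be constructed without a presentation, as was first shown by De Renzi \cite{DR}.

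We assume no presentation. Instead we prove one in Theorem \ref{thm:pres}, with Kirby's theorem as the only deep topological input. The announced presentation then follows.

\begin{thmA}[\S\ref{subsection:BDSV}]\label{thmA:pres}
The realisation functor $\F(\mathcal O)\to\Bord{\mathrm{or}}$ is an equivalence of symmetric monoidal bicategories.
\end{thmA}

The statement of Theorem \ref{thmA:pres} belongs to \cite{BDSV2}; only its proof is ours. Theorem \ref{thmA:main} goes beyond it. A representation of $\mathcal O$ includes four handle maps in addition to the ribbon structure, and we show that these are unique and determine when they exist.

\subsection{Extending the Reshetikhin--Turaev construction to other targets}

In the linear setting, one checks an identity between natural transformations by evaluating ribbon graphs coloured by objects and morphisms. These are the internal string diagrams of \cite{BDSV4}. In a general $\B$ there may be too few 1-morphisms $\one\to C$ for this to work. Our main step is to enlarge $\B$ so that every graph acquires a generic colouring, which detects all equalities. Isotopy invariance of ribbon graphs \cite{RT-ribbon,Shum,Turaev} then yields a coherence theorem for ribbon objects, Theorem \ref{thm:coherence}.

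The enlargement is a bicategorical form of the familiar procedure of adjoining indeterminates to a monoidal category \cite{HT}. Related coherence theorems for Frobenius and braided pseudomonoids are in \cite{DV,Verdon}. The Hopf pairing and its relation to Kirby colours go back to Lyubashenko \cite{Lyu}; see also \cite{KL,Virelizier}. Kirby calculus was used in \cite{BP,BBDP} to present the ordinary category of connected surfaces with one boundary circle. The half-signature bicategories and the weights of the handles are Lim's \cite{Lim,LimHalf}.

\subsection{Overview of this paper}
In \S\ref{section:background} we fix our models of the bordism bicategories and define ribbon objects. The coherence theorem occupies \S\ref{section:coherence}. In \S\ref{section:rt} we construct a TQFT from a ribbon object equipped with a suitable Kirby colour. In \S\ref{section:classify} we prove that this extra structure exists uniquely for non-degenerate ribbon objects, and deduce Theorems \ref{thmA:main}--\ref{thmA:pres}.

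\subsection{Notations and conventions}
The monoidal product of $\B$ is $\bx$, its unit is $\one$ and its symmetry is $\tau$. Juxtaposition denotes horizontal composition and $\circ$ denotes vertical composition. Whiskering includes $\bx$-products with identities. We work in a universe in which $\B$ is small.

We write $\F(\mathcal P)$ for the symmetric monoidal bicategory with presentation $\mathcal P$. By \cite[Chapter 2]{SP}, symmetric monoidal functors out of $\F(\mathcal P)$, their transformations and their modifications may all be specified on generators. Every 2-morphism of $\F(\mathcal P)$ is a vertical composite of coherence isomorphisms and whiskered generators.

\section{The source and target bicategories}\label{section:background}

\subsection{Words and graphs}

Fix a finite set of symbols $v$, each with $p_v$ inputs and $q_v$ outputs. Consider the free symmetric monoidal bicategory on an object $C$ and 1-morphisms $v:C^{\bx p_v}\to C^{\bx q_v}$. We call its 1-morphisms \emph{words} and its 2-morphisms \emph{structural}.

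A word $W$ has a directed graph $\Gamma_W$ whose vertices are the occurrences of symbols. The half-edges at each vertex are numbered, as are the free ends. Isomorphisms of graphs must preserve the symbols and the numberings.

\begin{lem}\label{lem:graphs}
There is a symmetric monoidal $(2,1)$-category $\A$ with duals, whose objects are finite signed sets, whose 1-morphisms are such graphs (allowing directed cycles and circles), and whose 2-morphisms are isomorphisms of graphs. It has the following property. For any dualisable $C\in\B$ and any 1-morphisms $C^{\bx p_v}\to C^{\bx q_v}$, some symmetric monoidal functor $G:\A\to\B$ sends $+$ to $C$ and the one-vertex graphs to the given 1-morphisms, up to isomorphism.
\end{lem}
\begin{proof}
Let $\A_0$ be the $(\infty,1)$-category of oriented 1-dimensional bordisms. By the cobordism hypothesis in dimension one \cite{Lurie}, proved in detail in \cite{Harpaz}, it is freely generated by the dualisable object $+$. Thus $C$ gives a symmetric monoidal functor $G_0$ from $\A_0$ to the $(2,1)$-category underlying $\B$. Extend it cocontinuously to presheaves of spaces, with Day convolution.

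Let $E_v=+^{p_v}\sqcup-^{q_v}$, and let $Q$ be the free commutative algebra on the presheaf $\coprod_vE_v$. The space of maps between free $Q$-modules $Q\otimes E$ and $Q\otimes E'$ is
\[ \coprod_{(n_v)}\A_0\Big(E,\;E'\sqcup\bigsqcup_vE_v^{\sqcup n_v}\Big)_{h\prod_v\Sigma_{n_v}} . \]
Its fundamental groupoid is the groupoid of graphs from $E$ to $E'$. Let $\A$ be the $(2,1)$-truncation of the category of these free modules. The given 1-morphisms transpose to maps $G_0E_v\to\one$, and hence give an algebra map $G_0Q\to\one$. Take $G=G_0(-)\otimes_{G_0Q}\one$.
\end{proof}

When $C$ is dualisable, the interpretation of words therefore factors through $\A$. So structural 2-morphisms inducing the same isomorphism of graphs have the same image in $\B$. Conversely, every isomorphism $\Gamma_W\cong\Gamma_{W'}$ is induced by a structural 2-morphism. To see this, give the vertices distinct names and use the description of free symmetric monoidal categories by graphs \cite{JS}. We may thus identify words along isomorphisms of their graphs.

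\subsection{The bordism bicategories}

Unless stated otherwise, our symbols are the pants $m:C\bx C\to C$, the cup $i:\one\to C$, the copants $\Delta:C\to C\bx C$ and the cap $e:C\to\one$. Thickening $\Gamma_W$ gives a handlebody $H_W$. Its boundary is the surface depicted by $W$, together with one disc for each free end.

We use the models of \cite[\S2.1]{Lim} in which 1-morphisms are words. A 2-morphism $W\To W'$ of $\Bord{\mathrm{or}}$ is a diffeomorphism class of oriented bordisms with corners $M$. Filling in $H_W$, $-H_{W'}$ and one solid cylinder for each free end produces a closed manifold $\ol M$. A \emph{weight} on $M$ is the signature $n$ of a 4-manifold bounded by $\ol M$. Weights are composed by gluing 4-manifolds, and fractional shifts of weights are simply added.

For $t\ge1$, the 2-morphisms of $\Bord{t}$ are the pairs $(M,n)$ with
\[ n\in b_0(\ol M)+b_1(\ol M)+\chi(H_{W'})+\tfrac2t\mathbb Z . \]
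In $\Bord{c,t}$, each component of $M$ carries its own weight, subject to the corresponding condition. The extensions called $\mathrm{sig}/2$, $\mathrm{sig}$, $p_1$, $\mathrm{csig}/2$ and $\mathrm{csig}$ are the cases $1$, $2$, $6$, $(c,1)$ and $(c,2)$; see \cite[\S5.3]{Lim}. We treat all $X\in\{\mathrm{or},\,t,\,(c,t)\}$ together.

\subsection{Ribbon objects}

\begin{defn}[cf.\ \cite{BDSV2,BDSV4}]\label{defn:ribbon}
A \emph{ribbon object} of $\B$ is a balanced braided pseudomonoid $(C,m,i,\alpha,\lambda,\rho,\beta,\theta)$ with the following properties.
\begin{enumerate}
\item There are adjunctions $m\dashv\Delta$ and $i\dashv e$. We denote their units and counits by $\eta,\epsilon$ and $\nu,\mu$ respectively.
\item The mates $\phi_1:(m\bx1)(1\bx\Delta)\To\Delta m$ and $\phi_2:(1\bx m)(\Delta\bx1)\To\Delta m$ of $\alpha^{\pm1}$ are invertible.
\item We have $em(\theta\bx1)=em(1\bx\theta)$.
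\end{enumerate}
\end{defn}

The $\phi_k$, the unitors and their mates give snake isomorphisms for the pairing $em$ and the copairing $\Delta i$. In particular $C$ is self-dual.

The category $\cC=\B(\one,C)$ is balanced braided monoidal, with product $x\otimes y=m(x\bx y)$ and unit $i$. Let $P=m\Delta i\in\cC$ be the punctured torus and $T=eP$ the torus. The \emph{Hopf pairing} $\omega:P\otimes P\to i$ applies the double braiding to the middle two of the four legs, and then applies $\epsilon$ twice.

\begin{defn}\label{defn:nondeg}
A ribbon object is \emph{non-degenerate} if there exist adjunctions $\Delta\dashv m$ and $e\dashv i$, and if $\omega$ is \emph{perfect}, that is, the evaluation of a duality in $\cC$.
\end{defn}

A \emph{ribbon expression} $\gamma:W\To W'$ is a formal vertical composite of structural 2-morphisms and whiskered copies of the \emph{ribbon generators}
\[ \alpha^{\pm1},\ \lambda^{\pm1},\ \rho^{\pm1},\ \beta^{\pm1},\ \theta^{\pm1},\ \phi_1^{-1},\ \phi_2^{-1},\ \eta,\ \epsilon,\ \nu,\ \mu . \]
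By an \emph{embedding} $H_W\to H_{W'}$ we mean an isotopy class of orientation-preserving embeddings which fix the boundary discs and otherwise avoid the boundary. Equivalently, it is a ribbon graph of shape $\Gamma_W$ in $H_{W'}$, up to isotopy.

Every ribbon expression has an embedding $j_\gamma$, defined by composition from the following cases.
\begin{itemize}
\item Structural 2-morphisms and invertible generators give the evident diffeomorphisms. Those of $\beta$ and $\theta$ are right-handed, and those of $\alpha,\lambda,\rho,\phi_k^{-1}$ are planar.
\item $\eta$ places two parallel strands in a ball.
\item $\epsilon$ places a planar genus one handlebody in a solid cylinder.
\item $\mu$ places two balls at the ends of a solid cylinder.
\item $\nu$ gives the empty embedding.
\end{itemize}

The circle is a ribbon object of each $\Bord{X}$; compare \cite[\S2]{BDSV2} and \cite[\S5.1]{Lim}. Here $\gamma$ is realised by the complement of $j_\gamma$, with bounding 4-manifold $H_{W'}\times[0,1]$ and weight zero. Each axiom holds because its two sides have the same embedding.

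\section{Ribbon graphs in a bicategory}\label{section:coherence}

Let $m^{(p)}:C^{\bx p}\to C$ be the iterated product, with $m^{(0)}=i$ and $m^{(1)}=\id$, and let $\Delta^{(p)}$ be its right adjoint. We call $S=\Delta^{(q)}m^{(p)}$ a \emph{ball word}, since $H_S$ is a ball. The words $m,i,\Delta,e,\id_C$ and $ei$ are all ball words.

\begin{thm}\label{thm:coherence}
Let $C$ be a ribbon object of $\B$, let $W$ be a word, and let $S$ be the ball word with the same source and target.
\begin{enumerate}
\item Every embedding $j:H_W\to H_S$ is $j_\gamma$ for some ribbon expression $\gamma$.
\item The 2-morphism of $\B$ defined by $\gamma$ depends only on $j$.
\end{enumerate}
\end{thm}

We denote this 2-morphism by $\br j$. It satisfies $\br j\circ\gamma=\br{j\circ j_\gamma}$ for every ribbon expression $\gamma$ with target $W$.

\subsection{Realising embeddings}

\begin{proof}[Proof of Theorem \ref{thm:coherence}(1)]
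Choose a generic diagram of $j(\Gamma_W)$ with all vertices upright. Cut it into horizontal layers, each containing one vertex, crossing, twist, maximum or minimum. Replace crossings by $\tau$, twists by identities, maxima by $em$ and minima by $\Delta i$. This gives a word $W'=N_l\cdots N_1$, where each $N_h$ is a $\bx$-product of identities and at most one of $m,i,\Delta,e,\tau$. The diagram embeds $H_{W'}$ in $H_S$, with the same image as $j$ up to isotopy.

For a layer $N:C^{\bx a}\to C^{\bx b}$ there is an expression $m^{(b)}N\To m^{(a)}$ which embeds that layer as drawn. Besides associators and unitors, it uses $\epsilon$ for $\Delta$, $\mu$ for $e$, $\beta^{\pm1}$ for a crossing and $\theta^{\pm1}$ for a twist. Composing these gives $m^{(q)}W'\To m^{(p)}$. Its adjunct $W'\To S$ realises the embedding of $H_{W'}$.

It remains to compare $W$ with $W'$. The latter arises from the former by rerouting edges through pairings and copairings. By coherence for compact closed categories \cite{KeLa}, with the original vertices treated as distinct formal symbols, the two words are related by structural 2-morphisms, snake isomorphisms and the isomorphism $e\beta:em\cong em\tau$. These give an expression $W\To W'$ inducing a diffeomorphism $H_W\cong H_{W'}$ which is the identity near the original vertices. On each edge $D^2\times[0,1]$, it differs from the required diffeomorphism by some number of full twists. We correct these by powers of $\theta$.
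\end{proof}

\subsection{Some string calculus results}

\begin{lem}\label{lem:duals}
If $x:\one\to C$ has a right adjoint, then $x$ is dualisable in $\cC$. The dualisable objects of $\cC$ form a ribbon category $\cC^d$.
\end{lem}
\begin{proof}
The monoidal category $\cC$ is equivalent to that of right $C$-module endomorphisms of $C$, by $x\mapsto m(x\bx1)$. If $x\dashv x^R$, then $m(x\bx1)$ has right adjoint $(x^R\bx1)\Delta$. The lax module structure on this adjoint is $(x^R\bx1)\phi_2$, which is invertible. So the adjunction is one of module morphisms, and $x$ has a dual. As $\cC$ is braided, the dual is two-sided.

A coevaluation $i\to x\otimes x^*$ corresponds to a 2-morphism $\id_\one\To em(x\bx x^*)$. Definition \ref{defn:ribbon}(3) then shows that $\theta_{x^*}=(\theta_x)^*$.
\end{proof}

A \emph{state} of $N:C^{\bx p}\to C^{\bx q}$, with colours $x_a,y_b\in\cC^d$, is a 2-morphism
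\[ s:y_1\bx\cdots\bx y_q\To N(x_1\bx\cdots\bx x_p). \]
A 2-morphism $\gamma:N\To N'$ acts by postcomposition, $s\mapsto\gamma\cdot s$. By adjunction, the states of a ball word are the morphisms $y_1\otimes\cdots\otimes y_q\to x_1\otimes\cdots\otimes x_p$ of $\cC^d$.

A \emph{labelling} $f$ of a word $W$ consists of colours on the edges of $\Gamma_W$ and a state at each vertex. We also allow morphisms of $\cC^d$ to be placed on edges. Pasting all of these gives a state $s(f)$ of $W$. By naturality of the coherence isomorphisms of $\B$, a structural 2-morphism carries $s(f)$ to the state of the transported labelling.

Read from top to bottom, a labelling is a $\cC^d$-colouring of the ribbon graph $\Gamma_W$. For an embedding $j$ in a ball, let $F(j,f)$ be its operator invariant. This depends only on the isotopy class of $j$, and it is unchanged if the part of the graph inside a smaller ball is replaced by another graph with the same invariant. These facts hold in any ribbon category, with no linearity assumption \cite[Theorem I.2.5]{Turaev}.

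\begin{lem}\label{lem:string}
For every ribbon expression $\gamma:W\To S$ and every labelling $f$ of $W$, we have $\gamma\cdot s(f)=F(j_\gamma,f)$.
\end{lem}
\begin{proof}
This is clear for $\gamma=\id_S$, and it is preserved under precomposition with structural 2-morphisms. The target of each ribbon generator $\delta:V\To V'$ is a tree, so $H_{V'}$ is a ball. By induction and the locality of $F$, it suffices to prove the following claim. For each labelling $f$ of $V$, there is a labelling $f'$ of $V'$ with
\[ \delta\cdot s(f)=s(f')\qquad\text{and}\qquad F(j_\delta,f)=F(\id,f'). \]

For $\alpha,\lambda,\rho,\beta,\theta$ and their inverses, a state is a morphism of $\cC^d$ into a tensor product. The generator acts by composition with the corresponding constraint of $\cC$, which is what $j_\delta$ depicts. Every resulting morphism comes from a labelling.

By the definition of adjuncts, $\eta$ sends a pair of morphisms to their tensor product, and $\nu$ produces $\id_i$. Likewise $\epsilon$ and $\mu$ compose the labels of their two vertices. This proves the claim for these generators, and hence for the composites $\phi_k$.

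Finally, let $f$ be a labelling of $\Delta m$ with invariant $h:y_1\otimes y_2\to x_1\otimes x_2$. Colour the middle edge of $(m\bx1)(1\bx\Delta)$ by $x_1^*\otimes y_1$. Label its vertices by $\mathrm{coev}\otimes\id$ and by the transpose $x_1^*\otimes y_1\otimes y_2\to x_2$ of $h$. This labelling $f'$ has invariant $h$. Hence $\phi_1\cdot s(f')=s(f)$, which is the claim for $\phi_1^{-1}$. The case of $\phi_2^{-1}$ is symmetric.
\end{proof}

\subsection{The generic labelling}

\begin{lem}\label{lem:generic}
For each word $W$, there are a symmetric monoidal functor $J:\B\to\B'$ and a labelling $f$ of $W$ for the ribbon object $JC$, such that $\gamma\mapsto J\gamma\cdot s(f)$ is injective on 2-morphisms $W\To S$ of $\B$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:graphs} with a separate symbol for each vertex of $\Gamma_W$, obtaining $G:\A\to\B$. As a 1-morphism of $\A$, the graph $\Gamma_W$ has no non-trivial automorphisms.

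Let $\B'$ have the same objects as $\B$. A 1-morphism $Y\to Y'$ is a pair $(E,N)$, with $E\in\A$ and $N:GE\bx Y\to Y'$. A 2-morphism $(E,N)\To(E',N')$ is a class of pairs
\[ u:E'\to E,\qquad \xi:N(Gu\bx1)\To N', \]
where two pairs are identified if an isomorphism $u\cong u'$ in $\A$ carries one to the other. Composition and $\bx$ are those of $\B$, with the parameters $E$ combined by disjoint union. Put $JN=(\emptyset,N)$.

To see that $\B'$ and $J$ are symmetric monoidal, equip $\mathcal W=\Fun(\A^{\mathrm{op}},\mathbf{Cat})$ with Day convolution. The functor $G$ extends to a symmetric monoidal left adjoint from $\mathcal W$ to the free cocompletion of $\B$. Hence $\B$ is a symmetric monoidal $\mathcal W$-enriched category, with hom objects $E\mapsto\B(GE\bx Y,Y')$. The Grothendieck construction, followed by passage to homotopy categories, is a lax symmetric monoidal functor $\mathcal W\to\mathbf{Cat}$ \cite{Ramzi}. Changing the enrichment along it \cite{GH} gives $\B'$, and including the fibre over $\emptyset$ gives $J$.

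Consider $x=(+,\id_C):\one\to C$ in $\B'$. It has right adjoint $x^R=(-,G(\mathrm{ev}))$. The unit $\id_\one\To x^Rx$ has $u=\mathrm{ev}$ and $\xi=\id$. The counit $xx^R\To\id_C$ has $u=\mathrm{coev}$, with $\xi$ the snake isomorphism coming from $\A$. In each triangle composite, $u$ is a single interval and $\xi$ is induced by its unique isomorphism with the identity interval. So both composites are identities of $\B'$. By Lemma \ref{lem:duals}, $x$ may be used as a colour.

Colour every edge of $\Gamma_W$ by $x$. Label each vertex $v$ by the state
\[ (v,\id):\ x^{\bx q_v}=(+^{q_v},\id)\To(+^{p_v},Gv)=(Gv)\,x^{\bx p_v}. \]
Pasting gives $s(f)=(\Gamma_W,\id)$, and therefore $J\gamma\cdot s(f)=(\Gamma_W,\gamma)$. Since $\Gamma_W$ has no non-trivial automorphisms, this class determines $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coherence}(2)]
Suppose $j_\gamma=j_{\gamma'}$. Applying Lemma \ref{lem:string} in $\B'$ gives $J\gamma\cdot s(f)=J\gamma'\cdot s(f)$. By Lemma \ref{lem:generic}, $\gamma$ and $\gamma'$ agree in $\B$.
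\end{proof}

We call the elements of the commutative monoid $\End(i)$ \emph{scalars}. A scalar $c$ can be inserted on any edge of a word, using a unitor. Inserting it anywhere in the source or target of $\br j$ gives the same result, which we write $c\br j$. Indeed, every such insertion equals $\br{j'}\circ(\id_W\bx(ec\circ\nu))$, where $j'$ is $j$ together with a small disjoint ball.

\section{The extended Reshetikhin--Turaev TQFT}\label{section:rt}

\subsection{Surgery structures}

Let $C$ be a ribbon object and let $\Omega:\id_\one\To T$ be a 2-morphism. An oriented framed knot determines an embedding of the solid torus $H_T$. So, for $j:H_W\to H_S$ and an oriented framed link $L$ in its complement, we may define
\[ \br{j,L}=\br{j\sqcup L}\circ(\id_W\bx\Omega^{\bx\#L}):W\To S . \]
By Theorem \ref{thm:coherence}, this is an isotopy invariant and does not depend on the order of the components. Let $g_\pm=\br{\id_{H_i},U_\pm}\in\End(i)$, where $U_\pm$ is a split unknot with framing $\pm1$. Adding $U_\pm$ to $L$ multiplies $\br{j,L}$ by $g_\pm$. Let $\br{\id,O}:\id_C\To\id_C$ denote the value of a straight strand encircled by a $0$-framed meridian $O$.

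There is an invertible planar expression
\[ \psi_1:m(1\bx P)\cong m(m\bx1)(1\bx\Delta i)\overset{\phi_1}{\Longrightarrow}m\Delta m(1\bx i)\cong m\Delta, \]
and its mirror image is $\psi_2:m(P\bx1)\To m\Delta$. Precomposing these with a unitor and $\mu P:iT\To P$ gives $\iota_1,\iota_2:\id_C\bx T\To m\Delta$. Both embed $H_T$ as the core of $H_{m\Delta}$. The strand runs through the left leg for $\iota_1$ and through the right leg for $\iota_2$.

\begin{defn}\label{defn:surgery}
A \emph{surgery structure} on $C$ consists of 2-morphisms $\Omega:\id_\one\To T$, $\mu^\dag:\id_C\To ie$ and $\nu^\dag:ei\To\id_\one$ such that:
\begin{enumerate}
\item[(S1)] $\iota_1\circ(\id\bx\Omega)=\iota_2\circ(\id\bx\Omega)$. We denote this 2-morphism by $\epsilon^\dag$.
\item[(S2)] $\mu^\dag$ and $\nu^\dag$ are the unit and counit of an adjunction $e\dashv i$.
\item[(S3)] $g_+=\id$, and $g_-$ has an inverse $z$, called the \emph{anomaly}.
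\item[(S4)] $z\br{\id,O}=\mu\circ\mu^\dag$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:slide}
If $\Omega$ satisfies \textup{(S1)}, then $\br{j,L}$ is unchanged when an edge of $\Gamma_W$ or a component of $L$ is slid over another component of $L$. If moreover $g_+=\id$, then $\br{j,L}$ depends neither on the orientation of $L$ nor on the choice of $\Omega$ with these two properties.
\end{lem}
\begin{proof}
Suppose that a strand is slid over a component $K$ along a band. A neighbourhood of the union of $K$, the band and a segment of the strand is an embedded copy of $H_{m\Delta}$. We parametrise it so that its core is $K$, with the given orientation and framing. The configurations before and after the slide then factor through $j_{\iota_1}$ and $j_{\iota_2}$, in one order or the other. Theorem \ref{thm:coherence} and (S1) show that their values agree. Note that (S1) is used only for the colour on $K$.

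Now let $\Omega,\Omega'$ both satisfy (S1) and $g_+=\id$. Let $K$ be coloured by $\Omega$, and add a split unknot $U=U_+$ coloured by $\Omega'$. Choose an embedded pair of pants with boundary curves $U$, $K$ and their oriented band sum $U+K$, which induces the framings. Three slides within this surface give
\[ (U,K)\rightsquigarrow(U,\,U+K)\rightsquigarrow(-K,\,U+K)\rightsquigarrow(-K,U), \]
where the first entry carries $\Omega'$ throughout. After removing $U$, we have replaced $K$ coloured by $\Omega$ with $-K$ coloured by $\Omega'$. The case $\Omega'=\Omega$ gives independence of orientations. The general case then gives independence of the colour.
\end{proof}

Let $M(j,L)$ be the complement of $j(H_W)$ in the result of surgery on $L\subset H_S$. This is a connected bordism $W\To S$. By the Lickorish--Wallace theorem, every connected bordism $W\To S$ arises in this way. Let $b_-(L)$ be the number of negative eigenvalues of the linking matrix.

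\begin{lem}\label{lem:kirby}
Given a surgery structure, the 2-morphism $RT(M):=z^{b_-(L)}\br{j,L}$ depends only on the oriented bordism $M=M(j,L)$.
\end{lem}
\begin{proof}
We use Kirby's theorem in its form for ribbon graphs \cite{Kirby,RT}; see also \cite[\S II.3]{Turaev}. It says that two surgery presentations of the same pair, consisting of a closed connected 3-manifold and a ribbon graph, are related by isotopies, slides of edges and link components over link components, and insertions and deletions of $U_\pm$.

Apply this to $\ol M$, regarding the ball complementary to $H_S$ as one more coupon, which we keep fixed. Slides change neither $\br{j,L}$ nor $b_-(L)$. Inserting $U_+$ also changes neither. Inserting $U_-$ multiplies $\br{j,L}$ by $z^{-1}$ and raises $b_-(L)$ by one.
\end{proof}

\begin{lem}\label{lem:circle}
The circle has a surgery structure in each $\Bord{X}$. When there are weights, $z$ raises the weight by $2$ and $\br{j,L}=(M(j,L),\,\sigma(L)-\#L)$.
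\end{lem}
\begin{proof}
Let $\Omega$ be the solid torus in which the planar longitude of $H_T$ bounds a disc, with weight $-1$. Let $\mu^\dag$ be the 2-handle attachment with weight $1$, and $\nu^\dag$ the 3-handle attachment with weight $-1$. Precomposition with $\Omega$ performs surgery on the core of $H_T$. It attaches a 2-handle to the bounding 4-manifold, and then lowers the weight by one. This gives the formula for $\br{j,L}$. In particular $g_+$ and $g_-$ are product bordisms of weights $0$ and $-2$, which proves (S3).

The two strands in (S1) become isotopic after surgery on the core, so (S1) holds. Condition (S2) is the cancellation of a 2-handle against a 3-handle. Both sides of (S4) are the complement of a strand passing once through the non-separating sphere of $H_{\id}\#(S^1\times S^2)$, and both have weight $1$.
\end{proof}

\subsection{Functoriality}

Let $\mathcal S^X$ be the finite presentation of a ribbon object with a surgery structure, with $z$ included among the generators, together with the following additions.
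\begin{itemize}
\item For $X=(c,t)$: an invertible generator $r:i\To i$ with $r^t=z$.
\item For $X=t$: an invertible generator $r:\id_\one\To\id_\one$ with $r^t\bx\id_i=z$.
\item For $X=\mathrm{or}$: the relation $z=\id$. Here we put $r=\id$.
\end{itemize}
Write $\F=\F(\mathcal S^X)$. Lemma \ref{lem:circle} gives a symmetric monoidal functor $|-|:\F\to\Bord{X}$, under which $r$ raises weights by $2/t$. A \emph{surgery cell} is a 2-morphism $r^k\br{j,L}$ of $\F$ with $k\in\mathbb Z$.

\begin{lem}\label{lem:cells}
Let $S$ be a ball word.
\begin{enumerate}
\item The functor $|-|$ maps the surgery cells $W\To S$ bijectively to the 2-morphisms $W\To S$ with connected underlying bordism.
\item Surgery cells are closed under precomposition with structural 2-morphisms and with all whiskered generators except $\nu^\dag$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{lem:kirby}, the surgery cells are the $r^kRT(M)$. The image of such a cell determines $M$. When there are weights, $k$ runs bijectively through the permitted weights on $M$. This proves (1).

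For (2), a ribbon expression changes the embedding, $\Omega$ adds a component to $L$, and $z$ and $r^{\pm1}$ change $k$. It remains to treat a whiskered $\mu^\dag:W\To W'$, which cuts an edge. Given $\br{j',L}$ with source $W'$, reconnect the two cut ends by a framed arc avoiding the rest of the graph and $L$. This gives an embedding $j$ with $j'=j\circ j_\mu$. By (S4),
\[ \br{j',L}\circ\mu^\dag=\br{j,L}\circ\mu\circ\mu^\dag=z\br{j,L\cup O}, \]
where $O$ is a meridian of the arc.
\end{proof}

Define $\eta^\dag$ to be the composite
\begin{equation}\label{eq:eta}
\Delta m\overset{\phi_1^{-1}}{\Longrightarrow}(m\bx1)(1\bx\Delta)\overset{\mu^\dag}{\Longrightarrow}(m\bx1)(1\bx ie\bx1)(1\bx\Delta)\cong\id_{C\bx C}.
\end{equation}

\begin{lem}\label{lem:adjoint}
In $\F$, the 2-morphisms $\epsilon^\dag$ and $\eta^\dag$ are the unit and counit of an adjunction $\Delta\dashv m$.
\end{lem}
\begin{proof}
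The bordisms $|\epsilon^\dag|$ and $|\eta^\dag|$ are the time reverses of $|\epsilon|$ and $|\eta|$, so the triangle identities hold for the underlying bordisms. In each triangle, the 4-dimensional 1-handle of $\eta^\dag$ cancels the 2-handle of $\epsilon^\dag$, and the weight is $1-1=0$. Thus the identities hold in $\Bord{X}$.

The two triangle composites have the ball words $m$ and $\Delta$ as targets, and do not involve $\nu^\dag$. They are surgery cells by Lemma \ref{lem:cells}(2), and hence identities by Lemma \ref{lem:cells}(1).
\end{proof}

\begin{thm}\label{thm:pres}
The functor $|-|:\F(\mathcal S^X)\to\Bord{X}$ is an equivalence of symmetric monoidal bicategories.
\end{thm}
\begin{proof}
Both sides have the same objects and 1-morphisms, so we need only show that $|-|$ is bijective on 2-morphisms.

\emph{Step 1: reduction to closed words.} Every object of $\F$ has a dual. By (S2) and Lemma \ref{lem:adjoint}, every 1-morphism has a left adjoint. Given $V,V':Y\to Y'$, let $\hat V,\hat V':\one\to Y^\vee\bx Y'$ be their transposes. There are bijections
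\[ \Hom(V,V')\cong\Hom(\hat V,\hat V')\cong\Hom\big((\hat V')^L\hat V,\id_\one\big), \]
which are preserved by symmetric monoidal functors. So it suffices to consider 2-morphisms $W\To\id_\one$ with $W$ a closed word.

\emph{Step 2: normal forms.} Call such a 2-morphism \emph{normal} if, for some decomposition $\Gamma_W\cong\Gamma_{W_1}\sqcup\cdots\sqcup\Gamma_{W_l}$, it equals
\begin{equation}\label{eq:normal}
(\nu^\dag\circ s_1)\bx\cdots\bx(\nu^\dag\circ s_l)
\end{equation}
with surgery cells $s_h:W_h\To ei$. The $W_h$ may be empty or disconnected. For $X=t$, we also allow a further factor $r^k$.

We claim that every 2-morphism $W\To\id_\one$ is normal. The identity of $\id_\one$ is normal, with $l=0$, and precomposition with structural 2-morphisms preserves normality. So it suffices to precompose \eqref{eq:normal} with a whiskered generator.

The generator $\nu^\dag$ adds a new factor. For $X=t$, the generator $r^{\pm1}$ changes $k$. If the target of any other generator lies within a single $W_h$, then Lemma \ref{lem:cells}(2) applies. Among these generators only $\mu^\dag$ has disconnected target. So the one remaining case is that of $\mu^\dag$, with its cap in $W_1$ and its cup in $W_2$, say.

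In this case write $W_1=eV_1$ and $W_2=V_2i$, where $V_1:\one\to C$ and $V_2:C\to\one$. In the embedding defining $s_1$, pull the cap to the top of the ball by an isotopy. This shows that $s_1=ea_1$ for a surgery cell $a_1:V_1\To i$. Similarly $s_2=a_2i$ for a surgery cell $a_2:V_2\To e$. By the interchange law and (S2),
\[ (\nu^\dag\nu^\dag)\circ(a_2\,ie\,a_1)\circ(V_2\mu^\dag V_1)=(\nu^\dag\nu^\dag)\circ(e\mu^\dag i)\circ(a_2a_1)=\nu^\dag\circ(a_2a_1). \]
Since $a_2a_1:V_2V_1\To ei$ is a surgery cell, the claim follows.

\emph{Step 3: comparison.} The factors of \eqref{eq:normal} realise the connected components of the underlying bordism $M$. Hence $M$ determines the decomposition of $\Gamma_W$, up to the order of the factors. The order is immaterial, because the category of endomorphisms of $\one$ is symmetric monoidal.

The bordism $|s_h|$ is obtained by removing a ball from the corresponding component $M_h$. As $M_h$ is connected, the result $M_h^\circ$ is unique up to diffeomorphism relative to the boundary. Thus $s_h=r^{k_h}RT(M_h^\circ)$. For $X=(c,t)$, each $k_h$ is determined by the weight of $M_h$. For $X=t$, the powers of $r$ combine into a single factor, which is determined by the total weight. For $X=\mathrm{or}$ they are trivial. This proves injectivity. Lemma \ref{lem:cells}(1) shows that every weighted bordism has the form \eqref{eq:normal}, which proves surjectivity.
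\end{proof}

\section{The classification of once-extended 3D field theories}\label{section:classify}

\subsection{Existence and uniqueness of surgery structures}

\begin{prop}\label{prop:unique}
A ribbon object admits at most one surgery structure.
\end{prop}
\begin{proof}
Consider two surgery structures. By Lemma \ref{lem:slide}, they give the same values $\br{j,L}$, and in particular the same $z$ and $\br{\id,O}$. Two adjunctions $e\dashv i$ differ by an automorphism $c$ of $i$. So (S4) gives $c\br{\id,O}=\br{\id,O}$.

Apply this identity to a segment of $U_+$. The unknot $U_+$ together with a $0$-framed meridian becomes $U_+\sqcup U_-$ after one slide. Hence $cz^{-1}=z^{-1}$, and $c=\id$. The two structures therefore have the same $\mu^\dag$ and $\nu^\dag$, and by \eqref{eq:eta} the same $\eta^\dag$. A counit determines its unit, so by Lemma \ref{lem:adjoint} they have the same $\epsilon^\dag$.

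Finally, $\psi_1^{-1}\circ\epsilon^\dag$ is given by tensoring with the adjunct $i\to P$ of $\Omega$. Thus $\epsilon^\dag$ determines $\Omega$.
\end{proof}

\begin{prop}\label{prop:exist}
A ribbon object admits a surgery structure if and only if it is non-degenerate.
\end{prop}
\begin{proof}
Suppose that $C$ has a surgery structure. The required adjunctions are given by (S2) and Lemma \ref{lem:adjoint}. By Theorem \ref{thm:pres}, it suffices to check that $\omega$ is perfect in $\Bord{c,1}$, where this is well known \cite{KL}. Indeed, $|\omega|$ is the complement in a ball of a Hopf link joined by two arcs to the output disc, which is the product of a punctured torus with an interval. The map $\Hom(y,y'\otimes P)\to\Hom(y\otimes P,y')$ induced by $\omega$ therefore only attaches a collar to part of the boundary, and so it is bijective.

Conversely, let $C$ be non-degenerate. Choose any adjunction $e\dashv i$, with unit $\mu^\dag$, and put $\pi=\mu\circ\mu^\dag\in\End(\id_C)$. Self-duality of $C$ and the adjunction $m\dashv\Delta$ give a bijection
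\begin{equation}\label{eq:coend}
\End(\id_C)\longrightarrow\Hom(P,i),\qquad\xi\longmapsto\epsilon i\circ m(\xi\bx1)\Delta i .
\end{equation}
Let $\kappa$ be the image of $\pi$. Since $\omega$ is perfect, there is a unique $\Lambda:i\to P$ with $\omega\circ(\Lambda\otimes\id)=\kappa$. Let $\Omega:\id_\one\To eP$ be its adjunct. By Theorem \ref{thm:coherence}, the map \eqref{eq:coend} sends $\br{\id,O}$ to $\omega\circ(\Lambda\otimes\id)$, for the appropriate orientation of $O$. Hence
\begin{equation}\label{eq:cut}
\br{\id,O}=\mu\circ\mu^\dag .
\end{equation}

\emph{The slide condition.} As $\omega$ is perfect, a 2-morphism $\id_C\To m(1\bx P)$ is determined by its transpose $m(1\bx P)\To\id_C$. The transpose of $\psi_1^{-1}\circ\iota_k\circ(\id\bx\Omega)$ has the form $\br{j_k,O}$. Here the loop of $P$ passes once through the hole of $H_{m\Delta}$, and the core $O$ of $H_{m\Delta}$ is a meridian of this loop. The strand passes on one side of the hole for $k=1$ and on the other for $k=2$.

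By \eqref{eq:cut}, we have $\br{j_k,O}=\br{j_k\circ j_\mu}\circ\mu^\dag$, where the loop is cut at the hole. The strand can be moved through the gap, so $j_1\circ j_\mu=j_2\circ j_\mu$. This proves (S1).

\emph{Invertibility of $g_\pm$.} Let $u:\id_C\To m\Delta$ be the unit of an adjunction $\Delta\dashv m$. Consider the composite
\[ \id_C\overset{u}{\Longrightarrow}m\Delta\overset{\mu^\dag}{\Longrightarrow}m(ie\bx1)\Delta\overset{\mu}{\Longrightarrow}m\Delta\overset{\epsilon}{\Longrightarrow}\id_C . \]
Its first half is the unit of $(e\bx1)\Delta\dashv m(i\bx1)$, and its second half is the counit of $m(i\bx1)\dashv(e\bx1)\Delta$. Both are invertible, since $m(i\bx1)$ is an equivalence. So $\kappa\circ ui$ is invertible, and $\kappa$ is a split epimorphism. Its transpose $\Lambda$ is therefore a split monomorphism.

Let $\Theta\in\Aut(P)$ apply $\theta$ to one leg. Then $\Theta^{\pm1}\circ\Lambda$ is a split monomorphism, so its transpose $\omega\circ((\Theta^{\pm1}\circ\Lambda)\otimes\id)$ is a split epimorphism. This transpose is the value of the loop of $P$ encircled by a meridian of framing $\pm1$. Sliding the loop over the meridian splits off $U_\pm$. By Lemma \ref{lem:slide}, the transpose equals $g_\pm\circ h_\pm$ for some $h_\pm:P\to i$. Thus $g_\pm$ has a right inverse, and it is invertible because $\End(i)$ is commutative.

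\emph{Normalisation.} Rescaling the chosen $\mu^\dag$ by an invertible scalar rescales $\Lambda$ and $g_\pm$ by the same scalar. We may therefore assume that $g_+=\id$, which gives (S3). Now keep $\Omega$ fixed, and rescale the unit of $e\dashv i$ by $z$ and its counit by $z^{-1}$. Then (S2) holds, and \eqref{eq:cut} becomes (S4).
\end{proof}

\subsection{The classification for an arbitrary target}\label{subsection:classify}

\begin{proof}[Proof of Theorem \ref{thmA:main}]
By Theorem \ref{thm:pres}, we may replace $\Bord{X}$ with $\F(\mathcal S^X)$. Every object of the source is dualisable, so all monoidal transformations and modifications are invertible.

A symmetric monoidal functor is a ribbon object with chosen right adjoints $\Delta,e$, a surgery structure, and the datum or condition prescribed by $X$. By Proposition \ref{prop:exist}, evaluation on the circle lands in the stated 2-groupoid and is essentially surjective.

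A transformation consists of an equivalence $\Phi:C\to C'$ and invertible 2-morphisms $\Phi_m,\Phi_i,\Phi_\Delta,\Phi_e$, natural with respect to each generating 2-morphism. We examine these conditions in turn.
\begin{itemize}
\item Naturality for $\alpha,\lambda,\rho,\beta,\theta$ says that $(\Phi,\Phi_m,\Phi_i)$ is a balanced braided monoidal equivalence.
\item Naturality for $\eta,\epsilon,\nu,\mu$ says exactly that $\Phi_\Delta,\Phi_e$ are obtained from $\Phi_m,\Phi_i$ by taking mates. These mates are invertible because $\Phi$ is an equivalence.
\item Transporting the surgery structure of $C$ along $\Phi$ gives one on $C'$. By Proposition \ref{prop:unique} it is the given one, so naturality for $\Omega,\mu^\dag,\nu^\dag$ is automatic.
\item Naturality for $\phi_k^{-1}$ and $z$ follows from that for $\phi_k$ and $g_-$. Naturality for $r$ says that $r$ is preserved.
\end{itemize}

A modification is a 2-isomorphism $\Phi\To\Phi'$ compatible with the four 2-morphisms above. Compatibility with $\Phi_m$ and $\Phi_i$ says that it is monoidal, and this implies compatibility with their mates. Hence evaluation on the circle is an equivalence on all hom categories.
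\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA:rt}]
By Proposition \ref{prop:unique}, $Z$ carries the surgery structure of the circle to the canonical one on its image. By Lemma \ref{lem:circle}, the bordism $\nu^\dag\circ z^k\br{j,L}$ is $M$ with weight $2k+\sigma(L)-\#L-1$. Solving for $k$ and applying $Z$ gives the formula. The last assertion follows from Steps 1 and 2 of the proof of Theorem \ref{thm:pres}.
\end{proof}

\begin{rk}
For a modular tensor category with Gauss sums $p_\pm$, one has $\Omega=p_+^{-1}\sum_x\dim(x)[x]$, summed over the simple objects, together with $\nu^\dag=p_+^{-1}$ and $z=p_+/p_-$. Theorem \ref{thmA:rt} then becomes the formula of \cite[\S3.2]{Lim}.
\end{rk}

\subsection{Linear theories over a commutative ring}\label{subsection:linear}

Over an algebraically closed field, a finite semisimple ribbon category is a direct sum of ribbon fusion categories, and $P$ is the coend $\bigoplus_xx^*\otimes x$. By \cite[Theorem 1.1 and \S1]{Shimizu}, the Hopf pairing of a ribbon fusion category is perfect exactly when its $S$-matrix is invertible.

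\begin{proof}[Proof of Theorem \ref{thmA:rings}]
Let $C$ be a ribbon object of $2\mathbf{Vect}_R$, and let $\mathbb I$ be its unit object. In the bicategory of $R$-linear profunctors, every functor has a right adjoint. Lemma \ref{lem:duals} then shows that every object of $C$ is dualisable as a presheaf. A dualisable presheaf is finitely generated projective, because the unit is, and so it is representable by Cauchy-completeness. Hence $C$ is a ribbon category. Each $\Hom(x,y)=e(x^*\otimes y)$ is a finitely generated projective $R$-module.

The object $\Delta(\mathbb I)$ is a retract of $a\bx a$ for some $a\in C$. By the snake isomorphism, $\id_C$ is a retract of the functor $\Hom(a^*,-)\otimes_Ra$. Thus $C\simeq\proj A$ with $A=\End(a)$. Since $a^*$ is a retract of a finite sum of copies of $a$, the bimodule $A$ is a retract of a finite sum of copies of $A\otimes_RA$. So $A$ is separable. Base change is symmetric monoidal, and so preserves non-degeneracy. Therefore a non-degenerate $C$ is modular over $R$.

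Conversely, let $C=\proj A$ be modular over $R$. A separable algebra which is finitely generated and projective over $R$ is symmetric \cite{EW}, and its $R$-projective modules are projective. A functor between the categories $\proj$ of two such algebras is given by a bimodule. By these two facts, the $R$-linear dual of the bimodule provides both a left and a right adjoint. This applies to $m$ and $i$. The $\phi_k$ are invertible because $C$ is rigid, and Definition \ref{defn:ribbon}(3) holds because $C$ is ribbon.

Finally, $\omega$ induces a map $P\to P^*$ between modules which are finitely generated and projective over $R$. It becomes invertible over every algebraically closed field. By Nakayama's lemma it is invertible, so $C$ is non-degenerate.
\end{proof}

\subsection{Comparison with the generators-and-relations approach}\label{subsection:BDSV}

The presentation $\mathcal O$ is given in \cite[Definitions 3, 4 and 7]{BDSV2}, and equation numbers in the next proof refer to that paper. It consists of a ribbon object, adjunctions $(\epsilon^\dag,\eta^\dag):\Delta\dashv m$ and $(\mu^\dag,\nu^\dag):e\dashv i$, and the further relations recalled below.

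\begin{proof}[Proof of Theorem \ref{thmA:pres}]
In $\F(\mathcal O)$, put $\Omega=e\epsilon^\dag i\circ\nu$. We show that $(\Omega,\mu^\dag,\nu^\dag)$ is a surgery structure with $z=\id$. Condition (S2) is one of the relations.

The rigidity relations (11) and (13) say that the $\phi_k^{-1}$ are the mates of the associators under $\Delta\dashv m$. Hence the unit $\epsilon^\dag$ is a map of left and of right $C$-modules. Restricting along $i$ gives $\epsilon^\dag=\iota_k\circ(\id\bx\Omega)$ for $k=1,2$, which is (S1); compare \cite[Lemma 14]{BDSV2}.

The modularity relation (20) reads $\epsilon\circ m(\theta\bx\theta^{-1})\Delta\circ\epsilon^\dag=\mu\circ\mu^\dag$. By Theorem \ref{thm:coherence}, its left side is $\theta\circ\br{\id,O}$, and also $\theta\circ\mu=\mu$. So $\br{\id,O}=\mu\circ\mu^\dag$.

The pivotality relation (17) says that applying $\epsilon^\dag$ to the sphere, then $\mu\circ\mu^\dag$ to one leg, and then $\epsilon$, gives the identity. Since $\theta\circ\mu=\mu$, we may also twist that leg. The composite is then the value of $U_+$ with a $0$-framed meridian, which is $g_+g_-$ by Lemma \ref{lem:slide}. The anomaly-freeness relation (21) says that one of $g_\pm$ is the identity. Hence both are, and (S3) and (S4) hold with $z=\id$.

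We obtain a functor $\F(\mathcal S^{\mathrm{or}})\to\F(\mathcal O)$ which is the identity on words. Its composite with the realisation functor is the equivalence of Theorem \ref{thm:pres}. Its image contains $\epsilon^\dag$ by (S1), and it contains $\eta^\dag$ by Lemma \ref{lem:adjoint} and the uniqueness of counits. So it is surjective on 2-morphisms. It follows that the realisation functor is bijective on 2-morphisms, and hence an equivalence.
\end{proof}

\end{document}
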